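\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,bbm}

\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\renewcommand\Im{\hbox{{\rm Im}}\,}
\renewcommand\Re{\hbox{{\rm Re}}\,}
\newcommand{\abs}[1]{{\lvert#1\rvert}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbD}{{\mathbb D}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\1}{\mathbbm{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{{\rm HS}}

\numberwithin{equation}{section}
\theoremstyle{plain}
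\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\begin{document}

\title[Sharp loss of derivatives for the Szeg\H o equation]{Schmidt subspaces and the sharp loss of derivatives for the cubic Szeg\H o equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The flow of the cubic Szeg\H o equation is continuous on the Hardy space and on its Sobolev subspaces $W^s$ of order $s\geq1/2$, and it conserves the norms of order $0$ and $1/2$. We prove that it preserves none of the spaces in between: for $0<s<1/2$, the solution with a generic initial datum in $W^s$ lies outside $W^s$ at every non-zero time. We also find the exact number of derivatives lost. The flow maps $W^s$ into $W^\sigma$ if $\sigma$ is smaller than
$\min\{s/(3-4s),\ s^2/(2-7s+8s^2)\}$, and fails to do so if $\sigma$ is larger. The proofs are based on the evolution of the Schmidt subspaces of Hankel operators.
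\end{abstract}


\maketitle

\section{Introduction and main results}\label{sec.a}

\subsection{Overview}

Let $\calH^2=\calH^2(\bbT)$ be the Hardy space and $P:L^2(\bbT)\to\calH^2$ the orthogonal projection. Much of the recent spectral theory of Hankel operators has been driven by the \emph{cubic Szeg\H o equation}
\begin{equation}
i\partial_tu=P(\abs{u}^2u),\qquad u(0)=u_0\in\calH^2,
\label{a1}
\end{equation}
for which they serve as Lax operators \cite{GG1,GG2,GGAst}. If $u_0$ has less than half a derivative in $L^2$, these operators need not be compact or even bounded. G\'erard and Pushnitski described the Schmidt subspaces of non-compact Hankel operators in \cite{GP1}. Later, by passing to unbounded operators, they constructed the flow of \eqref{a1} on the whole of $\calH^2$ \cite{GP3}.

These works leave open a basic question about this flow:
\emph{how much of the Sobolev regularity of a rough initial datum survives?}

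The $L^2$ norm and the Sobolev norm of order $1/2$ are both conserved, so one might expect the intermediate regularity to persist. We show that a definite part of it disappears instantly, and we compute this part exactly (Theorem~\ref{thm.main}).

The mechanism can be described in the language of \cite{GP1}. Each Schmidt subspace is the image of a model space under an isometric multiplier. The flow keeps the model space fixed and changes only the multiplier. A model space of large dimension can therefore store fast oscillations which are almost invisible at time zero and which the multiplier reveals later. The sharp exponent measures how large this amplification can be.

\subsection{The flow}\label{sec.a2}

We use the normalised Lebesgue measure $m$ on $\bbT$, and write $\norm{\cdot}$ and $(\cdot,\cdot)$ for the norm and the inner product of $L^2(\bbT)$. For $s\geq0$, let $W^s$ be the space of $u\in\calH^2$ with
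$$
\norm{u}_{W^s}^2=\sum_{k\geq0}(1+k)^{2s}\abs{\wh u_k}^2<\infty .
$$
G\'erard and Grellier \cite{GG1} proved that \eqref{a1} is globally well-posed in $W^s$ for every $s\geq1/2$. We denote the flow by $\Phi(t)$. By the main theorem of \cite{GP3}, it extends to a group of norm preserving maps of $\calH^2$, with $\Phi(t)u_0$ continuous in $u_0$ and in $t$. For a one-parameter group, this implies joint continuity in $(t,u_0)$, see \cite{CM}. The extension theorem has recently been proved for the matrix equation as well \cite{GLM}.

For $0<s<1/2$, the closest earlier result known to us is due to G\'erard and Koch \cite{GK}. They showed that if $u_0$ belongs to both $W^s$ and BMOA, then $\Phi(t)u_0\in W^{s(t)}$, where $s(t)>0$ decays exponentially in $\abs t$. This does not tell whether any regularity is really lost, and it does not apply to general data in $W^s$.

\subsection{Hankel operators and their Schmidt subspaces}\label{sec.a3}

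For a bounded symbol $u\in\calH^2$, consider the anti-linear Hankel operators
$$
H_uf=P(u\overline f),\qquad K_uf=P(\overline zu\overline f),\qquad f\in\calH^2 .
$$
Their squares are linear and non-negative. The Schmidt subspaces are the eigenspaces of these squares with non-zero eigenvalues. By \cite{GP1}, each of them has the form $p\Ran H_\Psi$, where $\Psi$ is inner and $p$ is an isometric multiplier on the model space $\Ran H_\Psi$. A rational symbol can be recovered from the singular values and the inner functions. We need the following form of this result.

\begin{theorem}[\cite{GGAst}; see also \cite{GP2}]\label{thm.GG}
Let $\rho_1>\dots>\rho_{2n}>0$, and let $\Psi_1,\dots,\Psi_{2n}$ be finite Blaschke products, possibly constant. Then the $n\times n$ matrix
$$
\calC(z)_{jk}=\frac{\rho_{2j-1}-\rho_{2k}z\Psi_{2j-1}(z)\Psi_{2k}(z)}{\rho_{2j-1}^2-\rho_{2k}^2}
$$
is invertible for $\abs z\leq1$. Define
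\begin{equation}
u(z)=\sum_{k=1}^nh_k(z),\quad\text{where}\quad\sum_{k=1}^n\calC(z)_{jk}h_k(z)=\Psi_{2j-1}(z).
\label{a2}
\end{equation}
Then $\norm u^2=\sum_j(\rho_{2j-1}^2-\rho_{2j}^2)$, and $\Phi(t)u$ is given by the same formula with $\Psi_r$ replaced by $e^{i(-1)^r\rho_r^2t}\Psi_r$. Every non-zero rational function in $\calH^2$ which vanishes at infinity has the form \eqref{a2}.
\end{theorem}

Here $\Ker(H_u^2-\rho_r^2)$ for odd $r$, and $\Ker(K_u^2-\rho_r^2)$ for even $r$, is the Schmidt subspace with the inner function $\Psi_r$.

\subsection{Main result: the exact loss of derivatives}

For $0<s<1/2$, put $\kappa=\max\{1,(1-2s)/s\}$ and
\begin{equation}
\sigma_*(s)=\frac{s}{1+2\kappa(1-2s)}=
\begin{cases}
\dfrac{s^2}{2-7s+8s^2},&0<s\leq1/3,\\[3mm]
\dfrac{s}{3-4s},&1/3\leq s<1/2.
\end{cases}
\label{a3}
\end{equation}
Note that $0<\sigma_*(s)<s$. For example, $\sigma_*(1/3)=1/5$ and $\sigma_*(1/4)=1/12$.

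\begin{theorem}\label{thm.main}
Let $0<s<1/2$.
\begin{enumerate}[\rm (i)]
\item
If $0\leq\sigma<\sigma_*(s)$, then $\Phi(t)$ maps bounded sets of $W^s$ to bounded sets of $W^\sigma$, locally uniformly in $t\in\bbR$.
\item
There is a dense $G_\delta$ subset of $W^s$, every element $u_0$ of which has the following two properties. First,
$$
\Phi(t)u_0\notin W^s\quad\text{for every }t\not=0 .
$$
Second, for all $t$ in a dense $G_\delta$ subset of $\bbR$ containing the non-zero rationals,
$$
\Phi(t)u_0\notin W^\sigma\quad\text{for every }\sigma>\sigma_*(s).
$$
\end{enumerate}
\end{theorem}

Together with \cite{GG1,GP3}, this settles the well-posedness of \eqref{a1} in all Sobolev spaces of non-negative order.

\begin{corollary}
Let $s\geq0$ and $t\not=0$. Then $\Phi(t)$ maps $W^s$ into itself if and only if $s=0$ or $s\geq1/2$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item
It follows that no conserved quantity of \eqref{a1} is both finite on $W^s$ and controls the $W^s$ norm, if $0<s<1/2$. The KdV and cubic Schr\"odinger equations, in contrast, have such quantities for continuous ranges of $s$ \cite{KVZ,KT}.
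\item
An instant loss of derivatives is known for supercritical wave and Schr\"odinger equations \cite{Lebeau,AC}. Those results rest on geometric optics, which we do not use.
\item
We do not know whether $\Phi(t)$ maps $W^s$ into the endpoint space $W^{\sigma_*(s)}$.
\end{enumerate}
\end{remark}

\subsection{The structure of the paper}

In Section~\ref{sec.b} we reduce Theorem~\ref{thm.main} to an a priori estimate (Theorem~\ref{thm.up}) and a statement on norm inflation (Theorem~\ref{thm.low}). Section~\ref{sec.c} introduces a transfer matrix, which is used in Section~\ref{sec.d} to prove the former. Section~\ref{sec.e} recasts \eqref{a2} as an interpolation problem, which is used in Section~\ref{sec.f} to prove the latter. These two halves of the paper are independent.

\section{The strategy of the proof}\label{sec.b}

\subsection{Two quantitative statements}

From now on, $s\in(0,1/2)$ is fixed and $\sigma_*=\sigma_*(s)$.

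\begin{theorem}\label{thm.up}
Let $C_0,t_0,\eps>0$. There is $C>0$ such that for every polynomial $u_0$ with $\norm{u_0}_{W^s}\leq C_0$, every $\abs t\leq t_0$ and every integer $N\geq2$, the function $u=\Phi(t)u_0$ satisfies
\begin{equation}
\sum_{k\geq0}\min\{k,N\}\abs{\wh u_k}^2\leq CN^{1-2\sigma_*+\eps}.
\label{b1}
\end{equation}
\end{theorem}

\begin{theorem}\label{thm.low}
Let $u_\flat\in\calH^2$ be a non-zero rational function vanishing at infinity, let $0<t_1<t_2$ and let $\sigma_*<\sigma<1/2$. Each of the following holds for some sequence of rational functions $u_j\to u_\flat$ in $W^s$:
$$
{\rm (i)}\ \ \norm{\Phi(t_1)u_j}_{W^\sigma}\to\infty;\qquad
{\rm (ii)}\ \ \inf_{t_1\leq t\leq t_2}\norm{\Phi(t)u_j}_{W^s}\to\infty .
$$
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
By the continuity of $\Phi(t)$ on $\calH^2$, estimate \eqref{b1} extends to all $u_0$ in the ball of $W^s$. It gives $\sum_{k\geq N}\abs{\wh u_k}^2\leq CN^{-2\sigma_*+\eps}$, and (i) follows.

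The function $(t,u_0)\mapsto\norm{\Phi(t)u_0}_{W^\sigma}\in[0,\infty]$ is lower semicontinuous on $\bbR\times\calH^2$ for every $\sigma\geq0$. So the sets
$$
\{u_0:\norm{\Phi(t_1)u_0}_{W^\sigma}>n\},\qquad
\{u_0:\min_{t_1\leq t\leq t_2}\norm{\Phi(t)u_0}_{W^s}>n\}
$$
are open in $W^s$. They are dense by Theorem~\ref{thm.low}, since the functions $u_\flat$ are dense. The symmetry $u(t,z)\mapsto\overline{u(-t,\overline z)}$ gives the same for negative times. Intersect these sets over all rational $t_1,t_2,\sigma$ and all integers $n$, and apply Baire's theorem. For $u_0$ in the intersection, the set of times at which $\norm{\Phi(t)u_0}_{W^\sigma}=\infty$ for all $\sigma>\sigma_*$ contains the non-zero rationals. It is a $G_\delta$ set by lower semicontinuity.
\end{proof}

\subsection{The origin of the exponent}

This subsection is only a guide and is not used in the proofs. Suppose that at time $t$ the solution has mass (squared $L^2$ norm) $\mu$ at frequency $N$, produced by amplifying a part of $u_0$ by a factor $R$. Initially this part had mass $\mu R^{-2}$. As the momentum $\sum k\abs{\wh u_k}^2$ is conserved, it had frequency $NR^2$. The condition $u_0\in W^s$ then reads $\mu R^{-2}(NR^2)^{2s}\lesssim1$. The largest possible amplification turns out to be $R\approx\mu^{-\kappa}$, and this gives $\mu\approx N^{-2\sigma_*}$.

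For the upper bound, we identify $R$ with the size of a $2\times2$ transfer matrix and estimate it by resolvents at a fixed distance from the real axis. For the lower bound, we attach an inner function of large degree to one member of a cluster of large singular values. The idea that clustered singular values with aligned angles produce concentration is due to G\'erard and Grellier \cite{GGAst}. They combined it with Baire's theorem to prove generic growth of high Sobolev norms as $t\to\infty$.

\subsection{Some preliminary identities}

Let $T_af=P(af)$ be the Toeplitz operator, $\1$ the constant function $1$, and $\calP$ the Poisson extension to $\bbD$. For bounded $v\in\calH^2$ we have $(K_vf,g)=(K_vg,f)$, $K_v^2=H_v^2-(\cdot,v)v$ and
\begin{equation}
\overline vf=T_{\overline v}f+\overline{zK_vf}=T_{\overline v}f-(f,v)+\overline{H_vf}\quad\text{on }\bbT .
\label{b2}
\end{equation}
Multiplying the first equality by $v$ and applying $P$, we get
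\begin{equation}
T_{\abs v^2}f=vT_{\overline v}f+K_v^2f .
\label{b3}
\end{equation}
For $z\in\bbD$, put
$$
D_vf(z)=(T_{\overline v}f)(z)-\overline{v(z)}f(z),\qquad
O_vf(z)=\calP\bigl[(\overline v-\overline{v(z)})f\bigr](z).
$$
The Poisson extension of \eqref{b2} gives
\begin{equation}
D_vf(z)=O_vf(z)-\overline{z(K_vf)(z)} .
\label{b4}
\end{equation}

For a smooth solution $u$ of \eqref{a1}, define the unitary operators $U=U(t)$ by $i\partial_tU=T_{\abs u^2}U$, $U(0)=I$. The Lax pair identities of \cite{GG1,GG2} imply
\begin{equation}
u(t)=Uu_0,\qquad H_{u(t)}^2=UH_{u_0}^2U^*,\qquad K_{u(t)}^2=UK_{u_0}^2U^* .
\label{b5}
\end{equation}
Let $\nu$ be the spectral measure of $H_u^2$ for the vector $\1$. Since $u=H_u\1$, the spectral measure for the vector $u$ is $y\,d\nu(y)$. By \eqref{b5}, the probability measure $\nu$ is independent of time.

\section{The transfer matrix}\label{sec.c}

In this section $u$ is a smooth solution. For $\lambda\in\bbC\setminus[0,\infty)$, put
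$$
g=-\lambda(H_u^2-\lambda)^{-1}\1,\quad h=(H_u^2-\lambda)^{-1}u,\quad J=1-(h,u),\quad\eta=T_{\overline u}g-(g,u).
$$
We write $g^\sharp,h^\sharp$ for $g,h$ with $\overline\lambda$ in place of $\lambda$. By \eqref{b5}, $J$ is independent of time. Since $(K_u^2-\lambda)h=Ju$, we have
\begin{equation}
1/J=1+((K_u^2-\lambda)^{-1}u,u).
\label{c1}
\end{equation}
The next lemma is a resolvent counterpart of the Adamyan--Arov--Krein identity for Schmidt pairs, see \cite{AAK} and \cite[Section~7]{GP1}. These resolvent vectors are also used in \cite{GG2}.

\begin{lemma}\label{lma.c1}
In $\bbD$ we have $g(T_{\overline u}h+J)-h\eta=J$ and
\begin{equation}
T_{\overline u}h+J=\overline uh+O_uh+\overline{g^\sharp},\qquad
\eta=\overline ug+O_ug+\lambda\overline{h^\sharp}.
\label{c2}
\end{equation}
Further, for every $y>0$,
\begin{equation}
\norm{(H_u^2+y)^{-1}\1}_{L^\infty}\leq y^{-1},\qquad\norm{(H_u^2+y)^{-1}u}_{L^\infty}\leq y^{-1/2}.
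\label{c3}
\end{equation}
\end{lemma}

\begin{proof}
By anti-linearity, $H_uh=\1-g^\sharp$ and $H_ug=-\overline\lambda h^\sharp$. So \eqref{b2} gives $T_{\overline u}h+J=\overline uh+\overline{g^\sharp}$ and $\eta=\overline ug+\lambda\overline{h^\sharp}$ on $\bbT$, which implies \eqref{c2}. Thus the analytic function $g(T_{\overline u}h+J)-h\eta$ equals $g\overline{g^\sharp}-\lambda h\overline{h^\sharp}$ on $\bbT$. The complex conjugate of this expression is the same expression for $\overline\lambda$, and so is analytic too. Hence the function is constant. Its value at $0$ is $g(0)=1-\int y(y-\lambda)^{-1}d\nu(y)=J$. For $\lambda=-y$ we obtain $\abs g^2+y\abs h^2=J\leq1$ on $\bbT$, which gives \eqref{c3}.
\end{proof}

\begin{lemma}\label{lma.c2}
Fix $t\in\bbR$. There are functions $a(z,\lambda)$, $b(z,\lambda)$, continuous in $z\in\bbD$ and entire of exponential type in $\lambda$, such that for all $f\in\calH^2$
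\begin{equation}
(U(t)f)(z)=\bigl(a(z,K_{u_0}^2)f\bigr)(z)+D_{u_0}\bigl(b(z,K_{u_0}^2)f\bigr)(z).
\label{c4}
\end{equation}
For non-real $\lambda$, with subscripts indicating time,
\begin{equation}
\begin{split}
Ja&=e^{-i\lambda t}g_t\bigl(O_{u_0}h_0+\overline{g_0^\sharp}\bigr)-h_t\bigl(O_{u_0}g_0+\lambda\overline{h_0^\sharp}\bigr),\\
Jb&=h_tg_0-e^{-i\lambda t}g_th_0 .
\end{split}
\label{c5}
\end{equation}
\end{lemma}

\begin{proof}
1) The function $\wt u=\overline u\abs u^2-\overline{P(\abs u^2u)}$ is analytic and vanishes at $0$. By \eqref{a1},
\begin{equation}
i\partial_tT_{\overline u}+T_{\overline u}T_{\abs u^2}=T_{\wt u}.
\label{c6}
\end{equation}
Let $K_{u_0}^2f=\lambda f$ and $F=U(t)f$. By \eqref{b3}, \eqref{b5} and \eqref{c6}, the column $\mathbf y=(F(z),T_{\overline u}F(z))$ solves
\begin{equation}
i\partial_t\mathbf y=\begin{pmatrix}\lambda&u(t,z)\\ \wt u(t,z)&0\end{pmatrix}\mathbf y .
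\label{c7}
\end{equation}
Let $(M_{jk})$ be the fundamental matrix of \eqref{c7}, equal to the identity at $t=0$. It is entire of exponential type in $\lambda$. Put $a=M_{11}+\overline{u_0(z)}M_{12}$ and $b=M_{12}$. Then \eqref{c4} holds for the eigenvectors of the compact operator $K_{u_0}^2$, hence for all $f$.

2) Let $\lambda$ be non-real. Since $h_t=U(t)h_0$ and $K_u^2h=\lambda h+Ju$, the same computation shows that $(h,T_{\overline u}h+J)$ solves \eqref{c7}. Next, \eqref{b5} and $T_{\abs u^2}\1=H_u^2\1$ give
$$
i\partial_tg=(T_{\abs u^2}-H_u^2)g=u\eta .
$$
By \eqref{c6} and $H_u^2g=\lambda(g-\1)$, we have $i\partial_t(T_{\overline u}g)=\wt ug-\lambda T_{\overline u}(g-\1)$. Removing the constant terms, we find $i\partial_t\eta=\wt ug-\lambda\eta$. So $e^{-i\lambda t}(g,\eta)$ also solves \eqref{c7}. By Lemma~\ref{lma.c1}, these two solutions have determinant $J$ at $t=0$. Expressing $(M_{jk})$ through them and using \eqref{c2}, we obtain \eqref{c5}.
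\end{proof}

\section{Proof of Theorem~\ref{thm.up}}\label{sec.d}

Put
$$
p=\frac2{1-2s},\qquad\mu=N^{-2\sigma_*},\qquad A_*=\mu^{-1/(p-2)},\qquad\theta=\min\{\tfrac13,1-2s\}.
$$
By the Sobolev embedding, $u_0$ is bounded in $L^p$. Fix a small $\eps>0$. In this section the constants in $\lesssim$ depend on $s,\eps,C_0,t_0$. We write $X\lessapprox Y$ if $X\lesssim N^{C\eps}Y$ with $C$ depending only on $s$. It suffices to show that the left side of \eqref{b1} is $\lessapprox N\mu$. By conservation of mass we may assume that $N$ is large.

\subsection{Large singular values}

Fix an integer $l_0>p/4$. For $B\geq1$, put
$$
\chi(y)=\prod_{l=1}^{l_0}\frac y{y+lB^2}.
$$

\begin{lemma}\label{lma.d1}
For $B\geq1$, $k\geq0$ and all $t$,
\begin{gather}
\int\chi(y)^2(B^2+y)\,d\nu(y)\lesssim B^{2-p+\eps},
\label{d1}\\
\norm{1_{(B^2,\infty)}(K_{u(t)}^2)z^k}^2\lesssim B^{-p+3\eps}.
\label{d2}
\end{gather}
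\end{lemma}

\begin{proof}
1) Let $\Gamma f=P(v\overline f)$, where $v\in L^\infty$ and $\norm v_{L^{p_1}}\lesssim1$ for some $p_1>2$. Put $E=1_{(B^2,\infty)}(\Gamma^2)$. We claim that
\begin{equation}
\norm{Ez^k}^2\lesssim B^{-p_1+\eps}.
\label{d3}
\end{equation}
Take $p_2>2$ close to $2$, and let $1/p_2+1/p_3=1/2$. Write $\Gamma=\Gamma_0+\Gamma_1$, where the symbols are the parts of $v$ with $\abs v\leq cB$ and $\abs v>cB$. For small $c$, the norm of $\Gamma_0$ on $L^{p_3}$ is at most $B/2$. The norm of $\Gamma_1:L^{p_3}\to L^2$ is $\lesssim B^{1-p_1/p_2}$. On $\Ran E$, the operator $\Gamma$ has an inverse of norm at most $1/B$. Iterating $E=\Gamma^{-1}E(\Gamma_1+\Gamma_0)$, we get
$$
Ez^k=\sum_{j\geq0}\Gamma^{-j-1}E\Gamma_1\Gamma_0^jz^k .
$$
So $\norm{Ez^k}\lesssim B^{-p_1/p_2}$, which proves \eqref{d3}.

2) Taking $\Gamma=H_{u_0}$ and $k=0$, we get $\nu((B^2,\infty))\lesssim B^{-p+\eps}$ for all $B\geq1$. This implies \eqref{d1}. Next, $1-\chi(y)$ is a combination of the fractions $B^2/(y+lB^2)$ with coefficients independent of $B$. By \eqref{c3}, $\abs{u-\chi(H_u^2)u}\leq CB$ on $\bbT$, at any time. By \eqref{d1}, $\norm{\chi(H_u^2)u}^2\lesssim B^{2-p+\eps}$. Hence $m\{\abs{u(t)}>2CB\}\lesssim B^{-p+\eps}$, and $u(t)$ is bounded in $L^{p-2\eps}$. Now \eqref{d2} follows from \eqref{d3}.
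\end{proof}

\subsection{The size of the transfer matrix}

Until the last step of the proof, we fix $A$ with $\sqrt\mu/2\leq A\leq A_*$ and put
$$
K=K_{u_0},\qquad E=1_{(A^2,4A^2]}(K^2),\qquad B=\max\{A,1\},\qquad R=B^{6-p}/\mu .
$$
Note that $R\geq B^4$. Define $N_0,N_1$ by
\begin{align*}
N_1&=N,&N_0&=NR^2&&\text{if }s\leq1/3,\\
N_1&=N^2R^2,&N_0&=(R^2N_1)^{1/(2s)}&&\text{if }s>1/3 .
\end{align*}
All these numbers are bounded by a power of $N$ depending only on $s$. In both cases,
\begin{equation}
R^2N_1N_0^{-2s}\leq(NR^2)^{1-2s},\qquad
(N^2R^2/N_1)^{1/3}\leq(NR^2)^\theta,
\label{d4}
\end{equation}
and $N_0^{1-2s-\theta}=(NR^2)^{1-2s-\theta}$. We work on the circle $z=r\zeta$, $\zeta\in\bbT$, where $r=1-1/N_1$.

The index $j$ below runs over the integers in $[B^2-1,4B^2]$, so that the intervals $[j,j+1)$ cover $(A^2,4A^2]$. Put
$$
\calT_j(z)=\max_{\abs{\lambda-j}\leq2}\bigl(\abs{a(z,\lambda)}+B\abs{b(z,\lambda)}\bigr).
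$$

\begin{lemma}\label{lma.d2}
There is a set $\Omega\subset\bbT$ with $m(\Omega)\lessapprox\mu B^{-2}$ such that $\sum_j\calT_j(r\zeta)^2\lesssim R^2$ for $\zeta\notin\Omega$.
\end{lemma}

\begin{proof}
1) Let $G(z)=\calP[\abs{u_0-u_0(z)}^2](z)$. The mean of $G(r\zeta)$ is $\sum_k(1-r^{2k})\abs{(\wh{u_0})_k}^2\lesssim N^{-2s}\leq\mu$. We include in $\Omega$ the set where $G(r\zeta)>B^2$. Outside this set, $\abs{O_{u_0}f(z)}^2\leq B^2\calP[\abs f^2](z)$.

Let $\abs{\Im\lambda}=3$. We denote by $\omega$ any fixed power of $\abs\lambda/B^2+B^2/\abs\lambda$. By \eqref{c1} and \eqref{c5},
\begin{equation}
\abs a+B\abs b\lesssim\omega\sum\calP\bigl[\abs g^2+B^2\abs h^2\bigr](z),
\label{d5}
\end{equation}
where the sum has four terms, corresponding to the times $0,t$ and the parameters $\lambda,\overline\lambda$.

2) By partial fractions,
$$
\frac1{y-\lambda}=\sum_{l=1}^{l_0}\frac{c_l}{y+lB^2}+\frac{\chi(y)}{\chi(\lambda)(y-\lambda)},\qquad\abs{c_l}+\abs{\chi(\lambda)}^{-1}\lesssim\omega .
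$$
Substitute $y=H_u^2$. By \eqref{c3}, the sum over $l$ contributes functions bounded by $C\omega$ to $g$ and $Bh$. We estimate the contribution of the last term in $L^2$. It follows that the right side of \eqref{d5} is $\lesssim\omega(1+F(z,\lambda))$, where $F\geq0$ and
$$
\int_\bbT F(r\zeta,\lambda)\,dm(\zeta)\leq B^2\int\frac{\chi(y)^2(B^2+y)}{\abs{y-\lambda}^2}\,d\nu(y).
$$

3) Apply Cauchy's formula in the strip $\abs{\Im\lambda}<3$ to $ae^{-(\lambda-j)^2}$ and $be^{-(\lambda-j)^2}$. Since $j+1\asymp B^2$, the factor $\omega$ is bounded by a constant times a power of $1+\abs{\lambda-j}$. Therefore $\calT_j\lesssim1+F_j$, where
$$
F_j(z)=\int_{\abs{\Im\lambda}=3}e^{-(\Re\lambda-j)^2/2}F(z,\lambda)\,\abs{d\lambda}.
$$
By \eqref{d1}, the mean of $\sum_jF_j(r\zeta)$ is $\lesssim B^{4-p+\eps}=R\mu B^{-2+\eps}$. Add to $\Omega$ the set where this sum exceeds $R$. Outside $\Omega$ we have $\sum_j\calT_j^2\lesssim B^2+R^2\lesssim R^2$.
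\end{proof}

\subsection{The spectral subspace at time zero}

\begin{lemma}\label{lma.d3}
Let $Lf(\zeta)$ be either $(Ef)(r\zeta)$ or $A^{-1}(D_{u_0}Ef)(r\zeta)$. Then
$$
Lf(\zeta)=\sum_n\phi_n(\zeta)(f,c_n)+(f,y(\zeta)),
$$
where the sum is finite, $c_n,y(\zeta)\in\calH^2$, and
\begin{gather}
\sum_n\bigl(\norm{\phi_n}_{L^1}\norm{c_n}\bigr)^{2\theta}\lessapprox A^{-2}(NR^2)^{1-2s-\theta},
\label{d6}\\
\int_\bbT\min\{N,R^2\norm{y(\zeta)}^2\}\,dm\lessapprox A^{-2}(NR^2)^{1-2s}.
\label{d7}
\end{gather}
\end{lemma}

\begin{proof}
Both bounds are stable under adding a bounded number of such representations, so we can treat the terms of $L$ one at a time.

1) We use the Coifman--Rochberg atomic decomposition \cite{CR}, \cite[Theorem~2.30]{Zhu} of $u_0'$ in the Bergman space with the weight $(1-\abs z^2)^{1-2s}$. It gives a hyperbolically separated sequence $\zeta_i\in\bbD$ such that, with $d_i=1-\abs{\zeta_i}^2$,
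$$
u_0=u_0(0)+\sum_i\alpha_i\varphi_i,\qquad\varphi_i(z)=\frac{d_iz}{1-\overline{\zeta_i}z},\qquad\sum_i\abs{\alpha_i}^2d_i^{1-2s}\lesssim1 .
$$
The converse half of that theorem holds for any separated sequence, and gives $\norm{\sum\alpha_i'\varphi_i}_{W^\eps}^2\lesssim\sum\abs{\alpha_i'}^2d_i^{1-2\eps}$ for any coefficients $\alpha_i'$.

Write $u_0=u_0(0)+v_0+v_1+v_2$ as follows. The terms with $d_i<1/N_0$ form $v_2$. Among the others, those with $\abs{\alpha_i}\leq AN^{-\eps}$ form $v_0$, and the rest form $v_1$. We denote the sum over the terms of $v_1$ by $\sum'$. Then $\norm{v_2}_{L^{2/(1-2\eps)}}\lesssim\norm{v_2}_{W^\eps}\lessapprox N_0^{-s}$. Also, for $\theta\leq\theta'\leq1$,
\begin{equation}
{\sum}'\bigl(\abs{\alpha_i}^2d_i/A^2\bigr)^{\theta'}\lessapprox A^{-2}{\sum}'\abs{\alpha_i}^2d_i^\theta\lesssim A^{-2}(NR^2)^{1-2s-\theta}.
\label{d8}
\end{equation}
By separation, the sum of $\abs{\varphi_i}$ over one dyadic range of $d_i\geq1/N_0$ is $O(\log N)$ on $\bbT$. So $\norm{v_0}_{L^\infty}\lesssim AN^{-\eps}\log^2N$. For large $N$, the norms of $K_{v_0}$, of $T_{\overline{v_0}}$ and of multiplication by $v_0$, on $L^{1/\eps}$ and on $L^{1/(1-\eps)}$, are therefore at most $AN^{-\eps/2}$.

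Let $e_i=\sqrt{d_i}/(1-\overline{\zeta_i}z)$ be the normalised reproducing kernel. We have
$$
K_{v_1}f={\sum}'\alpha_i(e_i,f)e_i,\qquad\norm{e_i}_{L^{1/(1-\eps)}}\lesssim d_i^{1/2-\eps}.
$$

2) Iterating $K^{-l}E=(K_{v_0}+K_{v_1}+K_{v_2})K^{-l-1}E$, we obtain
$$
E=\sum_{l<l_1}K_{v_0}^lK_{v_1}K^{-l-1}E+Z,\qquad
Z=\sum_{l<l_1}K_{v_0}^lK_{v_2}K^{-l-1}E+K_{v_0}^{l_1}K^{-l_1}E .
$$
Choose $l_1=l_1(s,\eps)$ so that $N^{-l_1\eps/2}\leq N_0^{-s}/A$. The first sum consists of rank one operators $(\cdot,c_{il})\phi_{il}$, where
$$
\phi_{il}=A^{-l}K_{v_0}^le_i,\qquad\norm{\phi_{il}}_{L^{1/(1-\eps)}}\lessapprox\sqrt{d_i},\qquad\norm{c_{il}}\leq\abs{\alpha_i}/A .
$$
By \eqref{d8}, they satisfy \eqref{d6}. By the symmetry of Hankel operators and H\"older's inequality,
\begin{equation}
\norm{Z^*f}\lessapprox A^{-1}N_0^{-s}\norm f_{L^{1/\eps}} .
\label{d9}
\end{equation}
If $(Zf)(r\zeta)=(f,y(\zeta))$, then
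\begin{equation}
\int_\bbT\norm{y}^2dm=\sum_kr^{2k}\norm{Z^*z^k}^2\lessapprox A^{-2}N_1N_0^{-2s}.
\label{d10}
\end{equation}
By \eqref{d4}, this gives \eqref{d7}. The first case of the lemma is proved.

3) Write $D_{u_0}=D_{v_0}+D_{v_1}+D_{v_2}$. The map $f\mapsto A^{-1}(D_{v_0}f)(r\,\cdot)$ has norm at most $2$ in $L^{1/(1-\eps)}$. So it preserves the bounds on $\phi_{il}$. Its composition with $Z$ satisfies the bound in \eqref{d10}, by \eqref{d9} with $f=z^k$ and $f=v_0z^k$.

Next, $D_{v_2}f(z)=\bigl(f,(v_2-v_2(z))/(1-\overline z\,\cdot)\bigr)$. The mean over $\abs z=r$ of the squared norm of this functional is at most $\norm{v_2}^2/(1-r^2)$. Hence $A^{-1}D_{v_2}E$ also satisfies the bound in \eqref{d10}.

For $D_{v_1}$ we use \eqref{b4}. The term $A^{-1}\overline{zK_{v_1}Ef}=A^{-1}\sum'\overline{\alpha_i}(f,Ee_i)\overline{ze_i}$ satisfies \eqref{d6}. The norm of the functional $f\mapsto O_{\varphi_i}f(z)$ is at most the $L^2$ norm of $\varphi_i-\varphi_i(z)$ times the Poisson kernel at $z$. This $L^2$ norm equals
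$$
o_i(z)=\frac{\bigl(d_i(1-\abs z^2)(1-\abs{\zeta_iz}^2)\bigr)^{1/2}}{\abs{1-\overline{\zeta_i}z}^2},
\quad\text{and so}\quad
\int_\bbT o_i(r\zeta)^{2/3}dm\lesssim(d_i/N_1)^{1/3}.
$$
Since $\min\{N,x^2\}\leq N^{2/3}x^{2/3}$, the contribution of $A^{-1}O_{v_1}E$ to \eqref{d7} is
$$
\lesssim(N^2R^2/N_1)^{1/3}{\sum}'\bigl(\abs{\alpha_i}^2d_i/A^2\bigr)^{1/3}.
$$
It remains to apply \eqref{d4} and \eqref{d8}.
\end{proof}

\subsection{Completing the proof}

Let $P_N$ be the orthogonal projection in $L^2(\bbT)$ onto the span of $1,z,\dots,z^{N-1}$. We first prove the Hilbert--Schmidt bound
\begin{equation}
A^2\norm{P_NU(t)E}_\HS^2\lessapprox N\mu+(NR^2)^{1-2s}B^{2-6\theta}.
\label{d11}
\end{equation}

1) Let $Yf(\zeta)=(U(t)Ef)(r\zeta)$. This is a contraction, and $\norm{P_NU(t)E}_\HS\leq4\norm{P_NY}_\HS$. Suppose that $V\subset\calH^2$ is a subspace of finite codimension $k$, and that $\abs{Yf(\zeta)}\leq\psi(\zeta)\norm f$ for $f\in V$ and $\zeta\notin\Omega$. Then
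\begin{equation}
\norm{P_NY}_\HS^2\lesssim k+Nm(\Omega)+\int_\bbT\min\{N,\psi^2\}\,dm .
\label{d12}
\end{equation}
Indeed, $V^\perp$ contributes at most $k$. Put $\Omega'=\Omega\cup\{\psi^2>N\}$. Then $\norm{P_N1_{\Omega'}}_\HS^2=Nm(\Omega')$, and $\norm{1_{\bbT\setminus\Omega'}Y|_V}_\HS^2\leq\int_{\bbT\setminus\Omega'}\psi^2dm$.

2) By \eqref{c4}, $Yf(\zeta)$ is a sum of two terms of the form $L(a_0(z,K^2)Ef)(\zeta)$. Here $L$ is as in Lemma~\ref{lma.d3}, and $a_0=a$ or $a_0=Ab$. We treat both in the same way. Put $E_j=1_{[j,j+1)}(K^2)E$. By Cauchy's estimates,
$$
a_0(z,K^2)E=\sum_{l\geq0}\sum_ja_{jl}(z)(K^2-j)^lE_j,\qquad\abs{a_{jl}(z)}\leq2^{-l}\calT_j(z).
$$
Outside $\Omega$, the term of $L$ containing $y$ contributes $O(R\norm{y(\zeta)})$ to $\psi$. This is controlled by \eqref{d7}. The other terms are
\begin{equation}
\phi_n(\zeta)\sum_ja_{jl}(z)\bigl(f,(K^2-j)^lE_jc_n\bigr).
\label{d13}
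\end{equation}
For given $n,l$, put $x=2^{-l}R\sqrt N\norm{\phi_n}_{L^1}\norm{c_n}$. Select the $\lfloor x^{2/3}\rfloor$ indices $j$ with the largest $\norm{E_jc_n}$, or all indices if there are fewer. For each selected $j$, require $V$ to be orthogonal to $(K^2-j)^lE_jc_n$.

If all indices are selected, then \eqref{d13} vanishes on $V$. Otherwise $x^{2/3}\lesssim B^2$, and the remaining indices satisfy $\norm{E_jc_n}\leq x^{-1/3}\norm{c_n}$. The ranges of the $E_j$ are mutually orthogonal. So by Lemma~\ref{lma.d2}, for $f\in V$ and $\zeta\notin\Omega$, the modulus of \eqref{d13} is $\lesssim\psi_{nl}(\zeta)\norm f$, where
$$
\psi_{nl}=2^{-l}Rx^{-1/3}\norm{c_n}\abs{\phi_n},\qquad\sqrt N\int_\bbT\psi_{nl}\,dm=x^{2/3}.
$$
Since $\min\{N,(\sum\psi_{nl})^2\}\leq\sqrt N\sum\psi_{nl}$, in either case the pair $(n,l)$ contributes
$$
\lesssim\min\{x^{2/3},B^2\}\leq x^{2\theta}B^{2-6\theta}
$$
to the right side of \eqref{d12}. Summing over $l$ and $n$ with the help of \eqref{d6}, we obtain \eqref{d11}.

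3) The definition \eqref{a3} of $\sigma_*$ means that $(N\mu^{-2\kappa})^{1-2s}=N\mu$. If $s\leq1/3$, then $\theta=1/3$, $p\leq6$ and $R\leq A_*^{6-p}/\mu=\mu^{-\kappa}$. If $s>1/3$, then $\kappa=1$ and $\theta=1-2s=2/p$, so that
$$
R^{2\theta}B^{2-6\theta}=\mu^{-2\theta}B^{6\theta-2}\leq\mu^{-2\theta}.
$$
In both cases the right side of \eqref{d11} is at most $2N\mu$.

The left side of \eqref{b1} equals $\sum_{k<N}\norm{K_{u(t)}z^k}^2$. Split the spectrum of $K_{u(t)}^2$ into the intervals $(A^2,4A^2]$, $A\in2^{\bbZ}$. By \eqref{b5}, each of them contributes at most $4A^2\norm{P_NU(t)E}_\HS^2$. For each of the $O(\log N)$ values with $\sqrt\mu/2\leq A\leq A_*$, this is $\lessapprox N\mu$. The smaller values of $A$ contribute at most $N\mu$ in total. By \eqref{d2}, the larger values contribute $\lesssim NA_*^{2-p+3\eps}\lessapprox N\mu$. Theorem~\ref{thm.up} is proved.

\section{An interpolation problem}\label{sec.e}

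\subsection{Adding one singular value at a time}

For a polynomial $X$, let $X^*$ be the polynomial with conjugate coefficients. Take distinct \emph{nodes} $\rho_1,\dots,\rho_k>0$, in any order, and unimodular \emph{values} $w_1,\dots,w_k$. We look for polynomials $X(\rho)$, $Y(\rho)$ such that
\begin{equation}
Y(\rho_r)=w_rX(\rho_r),\qquad r=1,\dots,k.
\label{e1}
\end{equation}
Here $X$ must be monic of degree $k$ and of the parity of $k$, while $Y$ must have degree less than $k$ and the opposite parity. Put $\Pi(\rho)=\prod_r(\rho^2-\rho_r^2)$. The next lemma is a boundary version of the Schur--Nevanlinna algorithm.

\begin{lemma}\label{lma.e1}
Problem \eqref{e1} has a unique solution, and $XX^*-YY^*=\Pi$. If a node $\rho_*$ with the value $w$ is added, the new solution is
\begin{equation}
\wt X=\rho X+cY^*,\quad\wt Y=\rho Y+cX^*,\qquad c=\rho_*\frac{wX-Y}{X^*-wY^*}(\rho_*),\quad\abs c=\rho_* .
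\label{e2}
\end{equation}
In the setting of Theorem~\ref{thm.GG}, let $z\in\bbT$, $k=2n$, $w_{2j-1}=\Psi_{2j-1}(z)$ and $w_{2j}=\overline{z\Psi_{2j}(z)}$. Then $u(z)$ is the coefficient of $\rho^{k-1}$ in $Y$.
\end{lemma}

\begin{proof}
The polynomial $XX^*-YY^*$ is even, monic of degree $2k$, and vanishes at $\pm\rho_r$. So it equals $\Pi$. For the difference $(X_0,Y_0)$ of two solutions, the same expression has degree less than $2k$ and therefore vanishes identically. On the imaginary axis it equals $\pm(\abs{X_0}^2+\abs{Y_0}^2)$, which proves uniqueness.

Since $\Pi(\rho_*)\not=0$, the numerator and the denominator in \eqref{e2} are non-zero, and they have the same modulus. Substitution shows that \eqref{e2} solves the enlarged problem. This proves existence, starting from $(X,Y)=(1,0)$ for $k=0$.

For the last statement, put $\Pi_0=\prod_j(\rho^2-\rho_{2j}^2)$ and
$$
X=\Pi_0\Bigl(1+\sum_j\frac{\rho_{2j}z\Psi_{2j}h_j}{\rho^2-\rho_{2j}^2}\Bigr),\qquad
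Y=\Pi_0\sum_j\frac{\rho h_j}{\rho^2-\rho_{2j}^2}.
$$
Then \eqref{e1} holds automatically for even $r$, and for odd $r$ it is the system in \eqref{a2}.
\end{proof}

In particular, $\norm u_{L^\infty}\leq\sum_r\rho_r$. The flow acts on all the values in the same way: $w_r\mapsto e^{-i\rho_r^2t}w_r$.

For $\beta,\beta'\in\bbD$, put
$$
\Delta(\beta,\beta')=\frac{\abs{\beta-\beta'}}{(1-\abs\beta^2)^{1/2}(1-\abs{\beta'}^2)^{1/2}}.
$$
This is the hyperbolic sine of half the hyperbolic distance. So moving $\beta$ or $\beta'$ by a bounded hyperbolic distance changes $1+\Delta$ by a bounded factor.

\subsection{Clusters of large nodes}\label{sec.e2}

We now let $A\to\infty$ and $\gamma\to0$ along a sequence. We put $\tau=A^2$ and use the variable $\xi=\rho^2-\tau$. Fix distinct non-zero numbers $a_1,\dots,a_d\in(-\frac12,\frac12)$. Consider the $k=2d+1$ nodes
\begin{equation}
\xi=0,\qquad\xi=a_j,\qquad\xi=a_j+\gamma_j,\qquad\text{where }\gamma/2\leq\gamma_j\leq\gamma,
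\label{e3}
\end{equation}
and the additional point $\xi_*=-\gamma$, that is, $\rho_*=\sqrt{\tau-\gamma}$. An odd number of nodes lie above $\rho_*$, and $-\Pi(\rho_*)\asymp\gamma$. Hence, for any values $w_r$,
\begin{equation}
\beta:=\frac{X(\rho_*)}{Y(\rho_*)}\in\bbD,\qquad1-\abs\beta^2\asymp\frac\gamma{\abs{Y(\rho_*)}^2}.
\label{e4}
\end{equation}
We call a sequence of polynomials $q(\xi)$ of degree $n$ \emph{admissible} if it converges to a polynomial $q_\infty$ of degree $n$ which has no common zeros with $q_\infty^*$.

\begin{lemma}\label{lma.e2}
Let $q$ be admissible of degree $n\leq d$, let $w_r=q^*(\xi_r)/q(\xi_r)$, and put $M=A^{k-2n}$.
\begin{enumerate}[\rm (i)]
\item
We have $\abs X\asymp\abs Y\asymp M$ for $-2\leq\xi\leq2$. Further, $X/Y\to q_\infty/q_\infty^*$ uniformly in a complex neighbourhood of $\xi=0$.
\item
There is $c>0$ such that for any unimodular values $w_r'$ with $\abs{w_r'-w_r}\leq c\gamma/M^2$, the corresponding point \eqref{e4} satisfies $\Delta(\beta,\beta')\lesssim1$.
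\end{enumerate}
\end{lemma}

\begin{proof}
1) Put $\Pi_\pm=\prod_r(\rho\pm\rho_r)$. The polynomial $Xq^*-Yq$ vanishes at the nodes. Using parity, we can write
\begin{equation}
Xq^*-Yq=\Pi_-(\rho)V(-\rho),\qquad Xq^*+Yq=\Pi_+(\rho)V(\rho),
\label{e5}
\end{equation}
where $V$ has degree $2n$ and its leading coefficient has modulus $\asymp1$. Use the variable $y=2A(\rho-A)$, so that $\xi=y+y^2/(4\tau)$. Write $V(\rho)=\varkappa v(y)$, where $\varkappa>0$ and the coefficients of $v$ form a unit vector. Then $V(-\rho)=\varkappa v(-4\tau-y)$.

For bounded complex $y$ we have $V(-\rho)=O(\varkappa\tau^{2n})$, $\Pi_+\sim(2A)^k$ and $\Pi_-/\Pi_+=O(\tau^{-k})$. Since $k>2n$, it follows from \eqref{e5} that
$$
\frac{2Xq^*}{\varkappa(2A)^k}=v+o(1),\qquad\frac{2Yq}{\varkappa(2A)^k}=v+o(1)
$$
locally uniformly in $y$. By Hurwitz's theorem, any limit point of $v$ is divisible by $q_\infty^*$ and by $q_\infty$. So it is a non-zero multiple of $q_\infty q_\infty^*$. Comparing the leading coefficients, we find $\varkappa\asymp A^{-2n}$. As $q_\infty$ has no real zeros, (i) follows.

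2) Let $(X',Y')$ be the solution for the values $w_r'$. Put $\delta=\max_r\abs{w_r'-w_r}$ and $M'=\max_{-2\leq\xi\leq2}\abs{X'}$, and consider
$$
S_1=XY'-YX',\qquad S_2=X^*X'-Y^*Y' .
$$
Both $S_1/\rho$ and $S_2-\Pi$ are polynomials in $\xi$ of degree less than $k$. At the nodes, $S_1$ and $S_2$ are $O(\delta MM')$. The derivative $d\Pi/d\xi$ has modulus $\asymp1$ at the node $0$ and $\asymp\gamma$ at the other nodes. So Lagrange's interpolation formula gives
\begin{equation}
\abs{S_1/\Pi}+\abs{S_2/\Pi-1}\lesssim\delta MM'/\gamma\qquad\text{for }\xi=\xi_*\text{ and for }1\leq\xi\leq2 .
\label{e6}
\end{equation}
We have $\Pi X'=S_2X+S_1Y^*$, and $X'/\rho$ is a polynomial in $\xi$ of degree $d$. Hence
$$
M'\lesssim\max_{1\leq\xi\leq2}\abs{X'}\lesssim M+\delta M^2M'/\gamma .
$$
For small $c$ this gives $M'\lesssim M$. Finally, $\Delta(\beta,\beta')=\abs{S_1(\rho_*)/\Pi(\rho_*)}\lesssim1$ by \eqref{e6}.
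\end{proof}

The next lemma supplies the polynomials $q$. It is a perturbation of the classical normality of Pad\'e approximants to Herglotz functions.

\begin{lemma}\label{lma.e3}
Let $\Theta(\xi)$ be either $t\xi$ or $t\xi+2\arctan\xi$, where $0<t_1\leq t\leq t_2$. If the numbers $a_j$ are small enough, depending on $d,t_1,t_2$, then there is an admissible $q$ of degree $d$ such that $q/q^*=e^{i\Theta}$ at the nodes \eqref{e3}, and $q_\infty/q_\infty^*-e^{i\Theta}$ has a simple zero at $0$. Moreover, $q$ depends continuously on $t$ and on the nodes, up to $\gamma=0$.
\end{lemma}

\begin{proof}
The function $e^{i\Theta}$ is meromorphic, inner in the upper half-plane, and not rational. So $f=\tan(\Theta/2)=\sum_{l\geq1}f_l\xi^l$ is a meromorphic Herglotz function with infinitely many poles. The numbers $f_{l+1}$ are then the moments of a positive measure with infinite support. Hence the determinants $\delta_n=\det(f_{i+j+1})_{0\leq i,j<n}$ are positive.

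We look for real polynomials $p_1,p_2$ of degree at most $d$, with $p_2(0)=1$, such that $p_2f-p_1$ vanishes at $2d+1$ points $\xi_r$. Written in divided differences, this is a square linear system which depends continuously on $t$ and the points, even when they merge. When all $\xi_r=0$, its determinant is $\pm\delta_d$. In that case, the value of $(p_2f-p_1)/\prod_r(\xi-\xi_r)$ at $0$ is $\pm\delta_{d+1}/\delta_d\not=0$. Also, $p_1/p_2$ has degree exactly $d$, since otherwise $\delta_d=0$ by Kronecker's theorem.

All three properties persist for small $\xi_r$, uniformly in $t\in[t_1,t_2]$. The polynomial $q=p_2+ip_1$ is as required.
\end{proof}

For $s<1/3$ we need the lower bound of Lemma~\ref{lma.e2} under a much larger perturbation than part (ii) allows. This is possible for a special choice of nodes.

\begin{lemma}\label{lma.e4}
Let $d=2$, $a_1=-a_2=a>0$, $\gamma_1=\gamma$ and $\gamma_2=a\gamma/(a+\gamma)$. Let $q=1+i\xi$ and $z\in\bbT$. Take the values $\overline zq^*/q$ at the nodes $\pm a$, and $q^*/q$ at the other three nodes. There is $c>0$ such that, uniformly for $\abs{z-1}\leq c\gamma/\tau$, we have $\abs{Y(\rho_*)}\gtrsim A^3$, and $X/Y\to q/q^*$ in a complex neighbourhood of $\xi=0$.
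\end{lemma}

\begin{proof}
Write $X=\rho X_0(\xi)$ and $Y=AY_0(\xi)$, where $X_0$ is monic quadratic and $\deg Y_0\leq2$. Put $f=\rho/A=\sqrt{1+\xi/\tau}$. Let $\chi=\overline z$ at the nodes $\pm a$ and $\chi=1$ at the others. Then \eqref{e1} reads $Y_0=f\chi X_0q^*/q$ at the nodes.

Let $\dot\Pi=d\Pi/d\xi$, and let $\mathcal L[G]=\sum_rG(\xi_r)/\dot\Pi(\xi_r)$ be the fourth divided difference. The choice of $\gamma_2$ ensures that $\dot\Pi(-a)=-\dot\Pi(a)$. Therefore
$$
\Lambda[G]:=\mathcal L[f\chi G]=\mathcal L[fG]+(\overline z-1)\frac{(fG)(a)-(fG)(-a)}{\dot\Pi(a)}.
$$
Here $\abs{(\overline z-1)/\dot\Pi(a)}\lesssim c/\tau$, and $f=1+\xi/(2\tau)+O(\tau^{-2})$ in $C^4[-1,1]$. Since $qq^*=1+\xi^2$ is even, for small $c$ we get
\begin{gather*}
\Lambda[qq^*]=O(\tau^{-2}),\qquad\abs{\Lambda[\xi qq^*]}\asymp\tau^{-1},\\
\abs{\Lambda[q^*]}+\abs{\Lambda[\xi q^*]}\lesssim\tau^{-1},\qquad\abs{\Lambda[q^*/q]}\asymp1 .
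\end{gather*}
For the last estimate, note that $q^*/q=2/q-1$ and $\abs{\mathcal L[1/q]}=\prod_r\abs{i-\xi_r}^{-1}$.

Write $iX_0=(\xi+\alpha_1)q+\alpha_2$. The identities $\mathcal L[Y_0]=\mathcal L[qY_0]=0$ become
$$
\Lambda[(\xi+\alpha_1)q^*]+\alpha_2\Lambda[q^*/q]=0,\qquad
\Lambda[(\xi+\alpha_1)qq^*]+\alpha_2\Lambda[q^*]=0 .
$$
The first gives $\abs{\alpha_2}\lesssim(1+\abs{\alpha_1})/\tau$. The second then gives $\tau^{-1}\lesssim(1+\abs{\alpha_1})\tau^{-2}$. Thus $\abs{\alpha_1}\gtrsim\tau$ and $iX_0/\alpha_1\to q$. The conditions at the nodes $0,\pm a$ now show that $iY_0/\alpha_1\to q^*$. Both assertions follow.
\end{proof}

\section{Proof of Theorem~\ref{thm.low}}\label{sec.f}

Fix a small $\eps>0$. Let $\tau=A^2\to\infty$ and
$$
\gamma=\tau^{-2s/(1-2s)-\eps}.
$$
The constants in this section are independent of $\tau$ and of $t\in[t_1,t_2]$.

\subsection{The initial data}

We use the nodes \eqref{e3}, with the $a_j$ small enough for Lemma~\ref{lma.e3}, in one of two ways.

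\emph{Case A.} Take the nodes of Lemma~\ref{lma.e4}, and $q_0=1+i\xi$. For $t\in[t_1,t_2]$, let $q_t$ be the quadratic polynomial of Lemma~\ref{lma.e3} with $\Theta=t\xi+2\arctan\xi$. Put $R=\tau^2$ and $\ell=c\gamma/\tau$.

\emph{Case B.} Take $d=2n$, with $n$ large and fixed, and $\gamma_j=\gamma$. Let $q$ be the polynomial of Lemma~\ref{lma.e3} with $\Theta=t_1\xi$. Factorise it as $q=q_{t_1}q_0^*$, where $q_0$ and $q_{t_1}$ are admissible of degree $n$. Put $R=\tau^{2n+1}$ and $\ell=c\gamma/R$. In this case the only positive time considered is $t=t_1$.

In both cases $c>0$ is a small constant, and
\begin{equation}
e^{-it\xi}q_0^*/q_0=q_t^*/q_t\quad\text{at the nodes \eqref{e3}.}
\label{f1}
\end{equation}
Let $I=\{e^{ix}:\abs x\leq\ell\}$. Define $\mu$ and the real number $N$ by
\begin{equation}
\mu=\tau\ell,\qquad\mu N^{2s}R^{-2(1-2s)}=\tau^{-\eps}.
\label{f2}
\end{equation}
Then $\mu\leq\gamma$, and $N$ is comparable to a power of $\tau$. Also, $(N\ell)^{2s}\geq R^{2(1-2s)}\tau^{-\eps}$, so $N\ell$ grows like a positive power of $\tau$.

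Represent $u_\flat$ as in Theorem~\ref{thm.GG}. Add to its singular values the nodes \eqref{e3} and the point $\rho_*$. In decreasing order, the new singular values with even indices are those at $\xi=a_j$ and $\xi=\xi_*$. To the nodes \eqref{e3} we assign constant inner functions, chosen so that the values $w_r(z)$ of Lemma~\ref{lma.e1} are $\overline zq_0^*/q_0$ at $\xi=a_j$ and $q_0^*/q_0$ at the other nodes. To $\rho_*$ we assign the Frostman shift
$$
\Psi_*=\frac{\vartheta+\beta_*}{1+\overline{\beta_*}\vartheta},
$$
where $\beta_*\in\bbD$ is chosen below, and $\vartheta$ is a Blaschke product with the zeros $(1-1/N)e^{ij/N}$, $j\in\bbZ$, $\abs j\leq N\ell$. Since $\abs{\vartheta'}$ is the sum of the Poisson kernels at these zeros,
\begin{equation}
\abs{\vartheta'}\asymp N\text{ on }I,\qquad\Var_{\bbT\setminus I}\vartheta\lesssim\log N,\qquad\Var_\bbT\vartheta\lesssim N\ell .
\label{f3}
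\end{equation}
Let $u(0)$ be the rational function \eqref{a2} with these data, and let $u(t)=\Phi(t)u(0)$.

For $z\in\bbT$, let $(X,Y)$ solve \eqref{e1} for all the nodes except $\rho_*$, with the values at time $t$. Put
$$
\beta_t(z)=\overline ze^{-it\rho_*^2}X(\rho_*)/Y(\rho_*)\in\bbD,\qquad\beta_*=\beta_{t_1}(1).
$$
These do not depend on $\Psi_*$. Now add the node $\rho_*$ by \eqref{e2}, with $\overline w=e^{it\rho_*^2}z\Psi_*$. The number $c$ in \eqref{e2} equals $\rho_*(\Psi_*-\beta_t)/(1-\overline{\beta_t}\Psi_*)$ times a unimodular factor independent of $\Psi_*$. Therefore, on $\bbT$,
\begin{equation}
u(t)=v_t+\omega_t\frac{\vartheta-\alpha_t}{1-\overline{\alpha_t}\vartheta},\qquad
\alpha_t=\frac{\beta_t-\beta_*}{1-\overline{\beta_*}\beta_t},\qquad\abs{\omega_t}=\rho_*,\quad\abs{v_t}\lesssim A .
\label{f4}
\end{equation}

By \eqref{e2}, the functions $v_t,\omega_t,\alpha_t$ are restrictions to $\bbT$ of rational functions of bounded degree. The real and imaginary parts of such a function have a bounded number of intervals of monotonicity. Hence
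\begin{equation}
\Var_\bbT v_t+\Var_\bbT\omega_t\lesssim A,\qquad\Var_\bbT\alpha_t\lesssim1 .
\label{f5}
\end{equation}
Likewise, for fixed $c_1>0$ the set $\{\abs{\alpha_t'}>c_1N\}$ consists of a bounded number of arcs. By \eqref{f5}, their total length is $O(1/N)$.

\subsection{The amplification}

\begin{lemma}\label{lma.f1}
On the arc $I$ we have $1-\abs{\alpha_0}\lesssim R^{-2}$ and $1-\abs{\alpha_{t_1}}\gtrsim1$. In Case A we also have $1-\abs{\alpha_t}\gtrsim\tau^{-2}$ on $I$ for all $t\in[t_1,t_2]$.
\end{lemma}

\begin{proof}
1) Since $1-\abs{\alpha_t}^2=(1+\Delta(\beta_t,\beta_*)^2)^{-1}$, we must estimate $\Delta(\beta_t(z),\beta_{t_1}(1))$. If a node $\rho_r$ of $u_\flat$ is added by \eqref{e2}, then $X\wt Y-Y\wt X=c\Pi$ with $\abs c=\rho_r$. So at the point $\rho_*$,
$$
\Delta(X/Y,\wt X/\wt Y)=\rho_r(\rho_*^2-\rho_r^2)^{-1/2}=O(1/A).
$$
We may therefore discard the nodes of $u_\flat$ in the definition of $\beta_t$.

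Let $(X,Y)$ now solve \eqref{e1} for the nodes \eqref{e3} and the values $e^{-it\xi_r}w_r(z)$. Put $F_{t,z}(\xi)=e^{-it\xi}X/Y$. Multiplying all the values by $e^{-it\tau}$ only multiplies $Y$ by the same number. Hence $\beta_t(z)=\overline zF_{t,z}(-\gamma)$. By the condition at the node $0$, the number $F_{t,z}(0)$ is independent of $t$ and $z$.

2) By \eqref{f1}, Lemma~\ref{lma.e2} applies at $z=1$ with $q=q_t$. It gives $M^2=\tau$ in Case A for $t\in[t_1,t_2]$, and $M^2=R$ in Case B for $t=0,t_1$. The estimates are uniform in $t$, because the lemma also applies along any convergent sequence of times. In each of these situations $\ell=c\gamma/M^2$. So \eqref{e4} and Lemma~\ref{lma.e2} give
\begin{equation}
1-\abs{\beta_t(1)}^2\asymp\gamma/M^2,\qquad\Delta(\beta_t(z),\beta_t(1))\lesssim1\quad\text{for }z\in I .
\label{f6}
\end{equation}
Here the factor $\overline z$ causes only a bounded hyperbolic displacement, as $\abs{z-1}\lesssim\gamma/M^2$. This proves the assertion about $\alpha_{t_1}$.

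3) By Lemmas~\ref{lma.e2}(i) and \ref{lma.e3}, the function $F_{t_1,1}-F_{0,1}$ converges near $0$ to a function with a simple zero at $0$. It vanishes at $0$, so its modulus at $-\gamma$ is $\asymp\gamma$. In Case B, \eqref{f6} now gives $\Delta(\beta_0(z),\beta_{t_1}(1))\asymp R$ on $I$.

In Case A, Lemma~\ref{lma.e4} allows us to replace $F_{0,1}$ by $F_{0,z}$ for any $z\in I$. Since $\abs{z-1}=o(\gamma)$, we get $\abs{\beta_0(z)-\beta_{t_1}(1)}\asymp\gamma$. The same lemma and \eqref{e4} give $1-\abs{\beta_0(z)}^2\lesssim\gamma\tau^{-3}$. With \eqref{f6}, we obtain $\Delta(\beta_0(z),\beta_{t_1}(1))\gtrsim\tau^2=R$.

Finally, in Case A we have $\beta_t(1)=F_{t,1}(0)+O(\gamma)$ for $t\in[t_1,t_2]$. So $\abs{\beta_t(1)-\beta_{t_1}(1)}\lesssim\gamma$, and \eqref{f6} gives $\Delta(\beta_t(z),\beta_{t_1}(1))\lesssim\tau$ on $I$.
\end{proof}

\subsection{The Sobolev norm at time zero}

\begin{lemma}\label{lma.f2}
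We have $u(0)\to u_\flat$ in $W^s$.
\end{lemma}

\begin{proof}
We write $u=u(0)$ and omit the subscript $0$ in \eqref{f4}.

1) Let us check that $\norm{u-u_\flat}^2\lesssim\gamma$. Fix $r<1$ such that $u_\flat$ is analytic for $\abs z\leq1/r$. For $\abs z\leq r$, split $\calC(z)$ into blocks according to the new and the old singular values. The new block has diagonal entries of modulus $\gtrsim A/\gamma$, and its other entries are $O(A)$. So its inverse is $O(\gamma/A)$. The mixed blocks are $O(1/A)$, and the old block is the matrix of $u_\flat$. By \eqref{a2}, $u-u_\flat=O(\gamma/A)$ for $\abs z\leq r$. Hence
$$
(u-u_\flat,u_\flat)=\int_\bbT(u-u_\flat)(r\zeta)\overline{u_\flat(\zeta/r)}\,dm(\zeta)=O(\gamma).
$$
Also, $\norm u^2-\norm{u_\flat}^2=O(\gamma)$ by Theorem~\ref{thm.GG}. The claim follows.

2) Next we show that for every arc $I'\subset\bbT$,
\begin{equation}
\Var_{I'}u\lesssim A(1+\Var_{I'}\vartheta).
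\label{f7}
\end{equation}
The function $z\Psi_*$ enters only one column of $\calC$, and does so linearly. Apply Cramer's rule and clear the denominators of the Blaschke products of $u_\flat$. We get
$$
u=(\mathcal N_0+\mathcal N_1\Psi_*)/\calD,\qquad\calD=\calD_0+\calD_1\Psi_*,
$$
where the four polynomials have degree at most $n_0=O(1)$ and $\calD_1(0)=0$. By Theorem~\ref{thm.GG}, $\calD$ has no zeros in $\overline\bbD$, and this remains true with any unimodular constant in place of $\Psi_*$. Hence $\abs{\calD_1}<\abs{\calD_0}$ on $\overline\bbD$. So the increment of $\arg\calD$ along any arc is bounded.

On $\bbT$, the function $\mathcal B=z^{n_0}\Psi_*\overline\calD/\calD$ is a finite Blaschke product, and $\mathcal B\overline u\in\calH^2$. Under these conditions, the Bernstein inequality for rational functions \cite{BE} states that $\abs{u'}\leq\norm u_{L^\infty}\abs{\mathcal B'}$ on $\bbT$. The increments of $\arg\mathcal B$, $\arg\Psi_*$ and $\arg\vartheta$ along $I'$ differ by bounded amounts. This proves \eqref{f7}.

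3) Let $I_0=I\cap\{\abs{\alpha'}\leq c_1N\}$, with $c_1$ small. It consists of a bounded number of arcs. Put
$$
e=1_{I_0}\,(u-v+\omega\alpha)=1_{I_0}\,\omega\vartheta\,\frac{1-\abs\alpha^2}{1-\overline\alpha\vartheta}.
$$
On $I_0$, the function $\phi=\arg(\overline\alpha\vartheta)$ has derivative $\asymp N$. By Lemma~\ref{lma.f1},
$$
\abs e\lesssim A\min\{1,R^{-2}/\dist(\phi,2\pi\bbZ)\}.
$$
So $\norm e^2\lesssim\tau\ell R^{-2}=\mu R^{-2}$. Put $e_1=u-u_\flat-e$. Both $e$ and $e_1$ are $O(A)$. By step 1, \eqref{f3}, \eqref{f5} and \eqref{f7},
$$
\Var_\bbT e\lesssim AN\ell,\qquad\Var_\bbT e_1\lesssim A\log N,\qquad\norm{e_1}^2\lesssim\gamma .
$$

For any function $f$ of bounded variation,
$$
\norm{f(e^{ix}\cdot)-f}^2\lesssim\min\{\norm f^2,\abs x\norm f_{L^\infty}\Var f\}.
$$
Integrating against $\abs x^{-1-2s}dx$, we see that the squared Sobolev seminorm of $f$ of order $s$ is $\lesssim\norm f^{2(1-2s)}(\norm f_{L^\infty}\Var f)^{2s}$. Applying this to $e_1$ and $e$, we obtain
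$$
\norm{u-u_\flat}_{W^s}^2\lesssim\gamma^{1-2s}(\tau\log N)^{2s}+\mu N^{2s}R^{-2(1-2s)}.
$$
This tends to zero by the choice of $\gamma$ and by \eqref{f2}.
\end{proof}

\subsection{Completing the proof}

\begin{lemma}\label{lma.f3}
Let $0<\sigma<1/2$ and $R_1\geq1$. If $1-\abs{\alpha_t}\gtrsim R_1^{-2}$ on $I$, then
$$
\norm{u(t)}_{W^\sigma}^2\gtrsim\mu N^{2\sigma}R_1^{-2(1-2\sigma)}.
$$
\end{lemma}

\begin{proof}
By \eqref{f3}, $I$ contains $\asymp N\ell$ disjoint arcs of length $\asymp1/N$, on each of which $\arg\vartheta$ increases by $4\pi$. By \eqref{f5} and the remark following it, on all but a bounded number of them $\abs{\alpha_t'}\leq N$ and the oscillations of $v_t$ and $\omega_t$ are at most $\rho_*/10$. Let $I'$ be such an arc.

The fraction in \eqref{f4} has argument $\arg\vartheta-2\arg(1-\overline{\alpha_t}\vartheta)$. So it takes every unimodular value on $I'$. Its derivative there is $O(NR_1^2)$. Consequently, for any $c_0\in\bbC$, we have $\abs{u(t)-c_0}\geq\rho_*/2$ on a subarc of $I'$ of length $\gtrsim1/(NR_1^2)$. The fractional Sobolev--Poincar\'e inequality (see \cite[Section~6]{DPV}), whose constant is invariant under scaling, now gives
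$$
\iint_{I'\times I'}\frac{\abs{u(t,\zeta)-u(t,\zeta')}^2}{\abs{\zeta-\zeta'}^{1+2\sigma}}\,dm\,dm
\gtrsim\inf_{c_0}\norm{u(t)-c_0}_{L^{2/(1-2\sigma)}(I')}^2
\gtrsim\tau(NR_1^2)^{2\sigma-1}.
$$
It remains to sum over the arcs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.low}]
By Lemma~\ref{lma.f2}, the data $u(0)$ converge to $u_\flat$ in both cases.

(i) Use Case A if $s\leq1/3$, and Case B if $s>1/3$. We have $R\asymp\mu^{-\kappa'}$ for some $\kappa'>0$. In Case A, $\mu=c\gamma$, so $\kappa'\to(1-2s)/s=\kappa$ as $\eps\to0$. In Case B, $\mu=c\tau\gamma/R$, so $\kappa'\to1=\kappa$ as $n\to\infty$. By Lemma~\ref{lma.f1}, Lemma~\ref{lma.f3} with $R_1=1$, and \eqref{f2},
$$
\norm{u(t_1)}_{W^\sigma}^2\gtrsim\mu N^{2\sigma}\asymp\tau^{-\eps\sigma/s}\mu^{1-(1+2\kappa'(1-2s))\sigma/s}.
$$
As $\kappa'\to\kappa$, the exponent of $\mu$ tends to $1-\sigma/\sigma_*<0$. Also, $\mu\leq\tau^{-2s/(1-2s)}$. So the right side tends to infinity, provided that $\eps$ is small enough and, in Case B, $n$ is large enough.

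(ii) Use Case A, whatever the value of $s$. By Lemma~\ref{lma.f1}, Lemma~\ref{lma.f3} with $R_1=\tau$ and $\sigma=s$, and \eqref{f2},
$$
\norm{u(t)}_{W^s}^2\gtrsim\mu N^{2s}\tau^{-2(1-2s)}=\tau^{2(1-2s)-\eps}
$$
for all $t\in[t_1,t_2]$. For small $\eps$ this tends to infinity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAK}
V.~M.~Adamyan, D.~Z.~Arov, M.~G.~Krein,
\emph{Analytic properties of the Schmidt pairs of a Hankel operator and the generalized Schur--Takagi problem,}
Math. USSR-Sb. \textbf{15} (1971), 31--73.

\bibitem{AC}
T.~Alazard, R.~Carles,
\emph{Loss of regularity for supercritical nonlinear Schr\"odinger equations,}
Math. Ann. \textbf{343} (2009), 397--420.

\bibitem{BE}
P.~Borwein, T.~Erd\'elyi,
\emph{Sharp extensions of Bernstein's inequality to rational spaces,}
Mathematika \textbf{43} (1996), 413--423.

\bibitem{CM}
P.~Chernoff, J.~Marsden,
\emph{On continuity and smoothness of group actions,}
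Bull. Amer. Math. Soc. \textbf{76} (1970), 1044--1049.

\bibitem{CR}
R.~R.~Coifman, R.~Rochberg,
\emph{Representation theorems for holomorphic and harmonic functions in $L^p$,}
Ast\'erisque \textbf{77} (1980), 11--66.

\bibitem{DPV}
E.~Di Nezza, G.~Palatucci, E.~Valdinoci,
\emph{Hitchhiker's guide to the fractional Sobolev spaces,}
Bull. Sci. Math. \textbf{136} (2012), 521--573.

\bibitem{GG1}
P.~G\'erard, S.~Grellier,
\emph{The cubic Szeg\H o equation,}
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{43} (2010), 761--810.

\bibitem{GG2}
P.~G\'erard, S.~Grellier,
\emph{Invariant tori for the cubic Szeg\H o equation,}
Invent. Math. \textbf{187} (2012), 707--754.

\bibitem{GGAst}
P.~G\'erard, S.~Grellier,
\emph{The cubic Szeg\H o equation and Hankel operators,}
Ast\'erisque \textbf{389} (2017).

\bibitem{GK}
P.~G\'erard, H.~Koch,
\emph{The cubic Szeg\H o flow at low regularity,}
S\'eminaire Laurent Schwartz, EDP et applications (2016--2017), Exp. No.~14.

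\bibitem{GP1}
P.~G\'erard, A.~Pushnitski,
\emph{Weighted model spaces and Schmidt subspaces of Hankel operators,}
J. London Math. Soc. \textbf{101} (2020), 271--298; arXiv:1803.04295.

\bibitem{GP2}
P.~G\'erard, A.~Pushnitski,
\emph{Inverse spectral theory for a class of non-compact Hankel operators,}
Mathematika \textbf{65} (2019), 132--156; arXiv:1803.06169.

\bibitem{GP3}
P.~G\'erard, A.~Pushnitski,
\emph{Unbounded Hankel operators and the flow of the cubic Szeg\H o equation,}
Invent. Math. \textbf{232} (2023), 995--1026.

\bibitem{GLM}
C.~Gu, M.~Li, P.~Ma,
\emph{An $H^2$ extension for the flow of the cubic matrix Szeg\H o equation via unbounded Hankel operators,}
arXiv:2611.36089.

\bibitem{KVZ}
R.~Killip, M.~Vi\c san, X.~Zhang,
\emph{Low regularity conservation laws for integrable PDE,}
Geom. Funct. Anal. \textbf{28} (2018), 1062--1090.

\bibitem{KT}
H.~Koch, D.~Tataru,
\emph{Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension,}
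Duke Math. J. \textbf{167} (2018), 3207--3313.

\bibitem{Lebeau}
G.~Lebeau,
\emph{Perte de r\'egularit\'e pour les \'equations d'ondes sur-critiques,}
Bull. Soc. Math. France \textbf{133} (2005), 145--157.

\bibitem{Zhu}
K.~Zhu,
\emph{Spaces of holomorphic functions in the unit ball,}
Springer, New York, 2005.

\end{thebibliography}

\end{document}
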